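\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title{Level of distribution for ternary cubic forms and sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the divisors of the values $F(\x)$, $|\x|\le B$, of a nonsingular integral cubic form in three variables. Square-root cancellation in complete exponential sums gives these values level of distribution $B^{3/2-\eps}$, just short of the square root of their size. The level is raised to $B^{59/39-\eps}$ for arbitrary weights, and to $B^{2-\eps}$ for well-factorable weights. The latter result holds for every absolutely irreducible nonlinear form. It follows that $F(\x)$ is a sum of two squares for $\asymp B^3/\sqrt{\log B}$ points, which answers Serre's question on the sharpness of his sieve bound in this case. If $F$ has no fixed prime divisor, then $F(\x)$ is also shown to have at most two prime factors for $\gg B^3/\log B$ points.
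\end{abstract}

\maketitle

\section{Introduction}

Given a quaternion algebra over $\Q(x_1,\dots,x_n)$, Serre \cite{Ser90} used the large sieve to bound the number of its specializations that split, and asked whether the bound has the true order of magnitude. Lower bounds are much harder, since they require the construction of rational points. They are known, for example, for the families of diagonal and of general plane conics \cite{Hoo,Guo,LRS}, for conic bundles of rank at most three over the projective line \cite{Sof}, and for families in which the number of variables is large enough for the circle method \cite{DLS}.

For the algebra $(-1,F)$, the question is how often the polynomial $F$ takes a value that is a sum of two squares. The half-dimensional sieve \cite{Iw76} answers it if the values of $F$ have a level of distribution exceeding the square root of their size. For a cubic form evaluated at points of size $B$, the level must therefore exceed $B^{3/2}$. Irreducible binary forms have level $B^{2-\eps}$, by lattice point arguments \cite{Gre,Dan}. For nonsingular forms in $n\ge3$ variables, Poisson summation and Deligne's estimates give the level $B^{2n/(n+1)-\eps}$, which suffices when $n\ge4$. Ternary cubic forms fall between the two methods: here one obtains $B^{3/2-\eps}$, and we know of no earlier improvement.

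To state our results, let $F$ be an integral form in $n\ge3$ variables. Fix a smooth compactly supported function $w$ on $\mathbb R^n$ and a residue class $\ba$ modulo $W$. We put
\[
X=\frac{B^n}{W^n}\int_{\mathbb R^n}w(\y)\,d\y,\qquad
g(d)=d^{-n}\#\{\x \bmod d: F(\x)\equiv0 \bmod d\}.
\]
For squarefree $d$ coprime to $W$ we define
\[
R_d=\sum_{\substack{\x\equiv\ba \bmod W\\ d\mid F(\x)}}w(\x/B)-g(d)X,
\]
and for all other $d$ we set $R_d=0$.

\begin{thm}\label{thm:level}
Let $B\ge2$ and $\eps>0$.
\begin{enumerate}
\item[(i)] If $F$ is a nonsingular ternary cubic form and $1\le D\le B^2$, then
\[
\sum_{d\le D}|R_d|\ll B^{\eps}\bigl(B^{1/20}D^{39/20}+B^{-3/5}D^{47/20}\bigr).
\]
\item[(ii)] Let $F$ be an absolutely irreducible form of degree at least $2$ in $n\ge3$ variables. If $\eta>0$, $1\le M,N\le B^{1-\eta}$ and $|\alpha_l|,|\beta_m|\le1$, then
\[
\sum_{l\le M}\sum_{m\le N}\alpha_l\beta_mR_{lm}\ll B^{n-1+\eps}(MN)^{1/2}.
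\]
\end{enumerate}
\end{thm}

Part (i) saves a power of $B$ over $B^3$ when $D\le B^{59/39-\eps}$, and $59/39=3/2+1/78$. Part (ii) gives the level $B^{2-\eps}$ for well-factorable weights. This exceeds $B^{2n/(n+1)}$ for every $n$, and it needs no hypothesis on the singular locus.

Our main application settles Serre's question for the algebras $(\delta,F)$, where $\delta$ is a non-square integer and $F$ is a nonsingular ternary cubic form. We state it in terms of integral representations.

\begin{thm}\label{thm:squares}
Let $F$ be a nonsingular integral ternary cubic form, and let $Q$ be an integral binary quadratic form whose discriminant is not a square. For large $B$ we have
\[
\#\{\x\in\Z^3:\ |\x|\le B,\ F(\x)\in Q(\Z^2)\}\asymp\frac{B^3}{\sqrt{\log B}}.
\]
\end{thm}

For instance, $x^3+y^3+z^3$ is a sum of two squares for $\asymp B^3/\sqrt{\log B}$ triples of size at most $B$. The upper bound is Serre's, and the lower bound is the new assertion. The method does not give an asymptotic formula.

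The exponent $3/2$ is also a barrier for almost primes, since the weighted sieve at level $B^{3/2-\eps}$ produces only values with at most three prime factors. Restricting $F$ to a plane and using the theorem of Heath-Brown and Moroz \cite{HBM} can produce primes, but at $O(B^2)$ points only. The two parts of Theorem \ref{thm:level} together give the following.

\begin{thm}\label{thm:P2}
Let $F$ be a nonsingular integral ternary cubic form, and suppose that no prime divides all of its values. For large $B$ there are $\gg B^3/\log B$ points $\x\in\Z^3$ with $|\x|\le B$ at which $F(\x)$ is positive, squarefree, and has at most two prime factors.
\end{thm}

We outline the proof of Theorem \ref{thm:level}. For moduli of size $D$, Poisson summation gives roughly
\[
\sum_d\lambda_dR_d\approx B^n\sum_{0<|\h|\le D/B}\ \sum_d\lambda_dS_d(\h),
\]
where $S_d(\h)$ is a normalized exponential sum over the zeros of $F$ modulo $d$. For a ternary cubic, $d^2S_d(\h)$ is essentially the $d$-th coefficient of the Artin $L$-function of the cubic field cut out by the line $\h\cdot\x=0$. Estimating each term separately gives $D^2$, which equals $B^3$ at $D=B^{3/2}$. At that point the sum over $d$ has length equal to the square root of the conductor, so this is a convexity bound. We improve it on average over $\h$. The sum is raised to a power, and a large sieve inequality is obtained by duality from the $L$-functions of tensor products. This follows Duke and Kowalski \cite{DK}. For related uses of H\"older's inequality and induced characters, see Lemke Oliver and Smith \cite{LOS}.

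Part (ii) uses no $L$-functions. If $d=lm$, the sum over $d$ factors, and we need the mean square of $\sum_{l\asymp L}\alpha_lS_l(\h)$ over $|\h|\le H$. When $H=L$, a second Poisson summation reduces this to the divisor bound. When $H<L$, we use the fact that $S_l(\h)$ is unchanged when $\h$ is multiplied by a unit modulo $l$. Each frequency of size $H$ thus reappears about $L/H$ times among those of size $L$, and we gain that factor. Lengthening a sum by positivity is a step in Heath-Brown's quadratic large sieve \cite{HB}. A gain from repeated terms, with sixth powers in the place of our scalars, is used in \cite{OAI}. We do not use any results from these two papers, and all of our theorems are unconditional.

\medskip
\textbf{Notation.} We write $e(t)=e^{2\pi it}$ and $\hat w(\y)=\int w(\x)e(-\x\cdot\y)\,d\x$, and $|\x|$ is the maximum norm. A starred sum runs over primitive integer vectors. The letter $p$ denotes a prime, and $\eps$ is a small positive number that may change from line to line. Unless we say otherwise, implied constants may depend on $F$, $Q$, $w$, $W$, $\eps$ and $\eta$.

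\section{Preliminaries}

\subsection{Integral points}

We need two counting results. The first follows from the dimension growth theorem, in the form due to Salberger \cite{Sal}, on summing over the multiples of each primitive zero.

\begin{lem}\label{lem:zeros}
An absolutely irreducible integral form of degree at least $2$ in $n\ge3$ variables has $O(Y^{n-2+\eps})$ integer zeros with $|\y|\le Y$, for $Y\ge1$.
\end{lem}

The second is the bound of Cohen and Serre for thin sets \cite[Chapter 13]{Ser97}.

\begin{lem}\label{lem:thin}
Let $Z$ be an irreducible variety of dimension $m$ over $\Q$, and let $\pi:Z\to\mathbb A^m$ be a dominant morphism of degree at least $2$. For $H\ge1$, the set $\pi(Z(\Q))$ contains $O_\pi(H^{m-1/2+\eps})$ integer points of norm at most $H$.
\end{lem}

\subsection{$L$-function results}

For a non-Galois cubic field $K$ of discriminant $d_K$, let $\sigma_K$ be the two-dimensional irreducible Artin representation with $L(s,\sigma_K)=\zeta_K(s)/\zeta(s)$. Its conductor is $|d_K|$.

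\begin{lem}\label{lem:artin}
Let $K$ and $K'$ be non-Galois cubic fields such that $d_Kd_{K'}$ is not a square. Then $L(s,\sigma_K\otimes\sigma_{K'})$ is entire, and for $\Re s\ge1/2$ we have
\[
L(s,\sigma_K\otimes\sigma_{K'})\ll|d_Kd_{K'}|^{1/2+\eps}(1+|\Im s|)^{1+\eps}.
\]
\end{lem}

\begin{proof}
The two representations are induced from cubic characters of the distinct quadratic fields $\Q(\sqrt{d_K})$ and $\Q(\sqrt{d_{K'}})$. Their tensor product is therefore induced from a character of the compositum. They are irreducible and self-dual and have different determinants, so the tensor product has no trivial constituent. Hence the $L$-function is that of a nontrivial Hecke character of finite order, and is entire. Its degree is $4$ and its conductor is at most $(d_Kd_{K'})^2$. The estimate is then the convexity bound \cite[\S5.2]{IK}.
\end{proof}

\subsection{Sieve estimates}

Let $(c_m)$ be a finitely supported sequence of non-negative numbers, and let $\mathcal P$ be a set of primes. Write $\Pi(z)$ for the product of the primes of $\m,athcal P$ below $z$. Suppose that
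\[
\sum_{d\mid m}c_m=g(d)X+r_d\qquad(d\mid\Pi(z)),
\]
where in this subsection $X>0$ is arbitrary and $g$ is any multiplicative function with $0\le g(p)<1$ on $\mathcal P$. We put
\[
\mathcal S(z)=\sum_{(m,\Pi(z))=1}c_m,\qquad V(z)=\prod_{p\mid\Pi(z)}(1-g(p)).
\]
The sieve has dimension $\kappa$ if, for some constant $C_0$,
\[
\frac{V(z_1)}{V(z_2)}\le\Bigl(\frac{\log z_2}{\log z_1}\Bigr)^{\kappa}\Bigl(1+\frac{C_0}{\log z_1}\Bigr)\qquad(2\le z_1\le z_2).
\]
The next two results are due to Iwaniec \cite{Iw76,Iw80}; see also \cite[Chapters 11, 12 and 14]{FI}.

\begin{lem}\label{lem:half}
Let $\kappa=1/2$ and $s>1$. There are constants $c_1,c_2>0$, depending only on $s$, such that for $z$ large in terms of $s$ and $C_0$,
\[
c_1XV(z)-\sum_{\substack{d\le z^s\\ d\mid\Pi(z)}}|r_d|\ \le\ \mathcal S(z)\ \le\ c_2XV(z)+\sum_{\substack{d\le z^s\\ d\mid\Pi(z)}}|r_d|.
\]
\end{lem}

A sequence $\lambda$ is \emph{well-factorable of level $D$} if, whenever $D=MN$ with $M,N\ge1$, it is the Dirichlet convolution of two sequences bounded by $1$ and supported on $[1,M]$ and $[1,N]$ respectively.

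\begin{lem}\label{lem:linear}
Let $\kappa=1$, $\eta>0$ and $D=z^s$, where $z$ is large in terms of $\eta$ and $C_0$. Then
\begin{align*}
\mathcal S(z)&\le XV(z)\bigl(2e^{\gamma}/s+\eta\bigr)+R^+&&(2\le s\le3),\\
\mathcal S(z)&\ge XV(z)\bigl(2e^{\gamma}s^{-1}\log(s-1)-\eta\bigr)-R^-&&(2\le s\le4).
\end{align*}
Each of $R^\pm$ is a sum of $O_\eta(1)$ expressions $\sum_{d\mid\Pi(z)}\lambda_dr_d$, in which $\lambda$ is well-factorable of level $D$ and does not depend on the sequence $(c_m)$.
\end{lem}

\section{Structure of the Remainder Terms}

\subsection{Exponential sums}

For squarefree $d$ and $\h\in\Z^n$, we define
\[
S_d(\h)=\frac1{d^n}\sum_{\substack{\x \bmod d\\ F(\x)\equiv0 \bmod d}}e\Bigl(\frac{\h\cdot\x}{d}\Bigr).
\]
Since $F$ is homogeneous, its zeros modulo $d$ are permuted by the units. Together with the Chinese remainder theorem, this gives
\begin{equation}\label{eq:mult}
S_d(v\h)=S_d(\h)\quad\text{if }(v,d)=1,\qquad
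S_{lm}(\h)=S_l(\h)S_m(\h)\quad\text{if }(l,m)=1.
\end{equation}
As $g(p)\ll1/p$, we also have
\begin{equation}\label{eq:trivial}
|S_d(\h)|\le S_d(\mathbf 0)=g(d)\ll d^{\eps-1}.
\end{equation}

\subsection{Poisson summation}

\begin{lem}\label{lem:poisson}
Let $1/4\le D\le B^2$ and $H=B^{\eps-1}D$. Let $\lambda_d$ be bounded by the divisor function, and supported on the squarefree $d\in(D,4D]$ in a single reduced residue class modulo $W$. Then
\[
\sum_d\lambda_dR_d\ll1+B^n\sup_{t\in\mathbb R}\ \sum_{0<|\h|\le H}\Bigl|\sum_d\lambda_dd^{it}S_d(\h)\Bigr|.
\]
\end{lem}

\begin{proof}
Let $\bar d$ be an inverse of $d$ modulo $W$. The points counted in $R_d$ are those congruent modulo $dW$ to $W\mathbf c+d\bar d\ba$, where $\mathbf c$ runs over the zeros of $F$ modulo $d$. Poisson summation in each class gives
\[
R_d=\frac{B^n}{W^n}\sum_{\h\ne\mathbf0}e\Bigl(\frac{\bar d\,\h\cdot\ba}{W}\Bigr)S_d(\h)\,\hat w\Bigl(\frac{B\h}{dW}\Bigr).
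\]
The first factor in the sum does not depend on $d$ on the support of $\lambda$. By the rapid decay of $\hat w$, the terms with $|\h|>H$ contribute $O(1)$ in total.

Take a smooth function $\phi$ supported on $[1/2,5]$ and equal to $1$ on $[1,4]$. The derivatives of $u\mapsto\phi(u)\hat w(\y/u)$ are bounded uniformly in $\y$. Mellin inversion therefore gives
\[
\hat w\Bigl(\frac{B\h}{dW}\Bigr)=\int_{\mathbb R}c_{\h}(t)\Bigl(\frac dD\Bigr)^{it}dt\qquad(D<d\le4D),
\]
where $c_{\h}(t)\ll(1+|t|)^{-2}$ uniformly in $\h$. The lemma follows.
\end{proof}

\subsection{Line sections of a cubic}\label{sub:lines}

In this subsection $F$ is a nonsingular ternary cubic form, and $C$ is the plane curve $F=0$. For primitive $\h$, choose a basis $\mathbf u,\mathbf v$ of the lattice $\{\x\in\Z^3:\h\cdot\x=0\}$, so that $\mathbf u\times\mathbf v=\pm\h$. Put $f_{\h}(s,t)=F(s\mathbf u+t\mathbf v)$.

The discriminant of $f_{\h}$ is an $SL_2$-invariant polynomial of degree $12$ in $(\mathbf u,\mathbf v)$. It is therefore a form $\Delta(\h)$ of degree $6$ in $\h$. This form vanishes exactly on the dual curve of $C$, which is an irreducible sextic. Hence $\Delta$ is absolutely irreducible.

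Let $b_{\h}$ be the completely multiplicative function with
\[
b_{\h}(p)=\#\{\xi\in C(\mathbb F_p):\h\cdot\xi=0\}-1.
\]
For all but finitely many $p$, the reduction of $C$ contains no line. Thus $b_{\h}(p)\ll1$, uniformly in $p$ and in primitive $\h$. Grouping the nonzero zeros of $F$ modulo $p$ by their projective class, we find that
\[
p^3S_p(\h)=1+p\,(b_{\h}(p)+1)-\#C(\mathbb F_p).
\]
By the Hasse bound it follows that
\begin{equation}\label{eq:Sp}
p^2S_p(\h)=b_{\h}(p)+c(p),\qquad c(p)=\frac{p+1-\#C(\mathbb F_p)}{p}\ll p^{-1/2},
\end{equation}
and in the same way that
\begin{equation}\label{eq:gp}
g(p)=p^{-1}+O(p^{-3/2}).
\end{equation}

Suppose that $f_{\h}$ is irreducible over $\Q$ and that $\Delta(\h)$ is not a square. Then $f_{\h}$ defines a non-Galois cubic field $K_{\h}$, and $\Delta(\h)$ is $d_{K_{\h}}$ times the square of an integer. Write $\sigma_{\h}=\sigma_{K_{\h}}$. Since $b_{\h}(p)+1$ is the number of zeros of $f_{\h}$ in $\mathbb P^1(\mathbb F_p)$, we have
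\begin{equation}\label{eq:trace}
b_{\h}(p)=\operatorname{tr}\sigma_{\h}(\operatorname{Frob}_p)\qquad(p\nmid\Delta(\h)).
\end{equation}

We call a pair $(\h,\h')$ of primitive vectors \emph{generic} if $f_{\h}$ and $f_{\h'}$ are irreducible and none of $\Delta(\h)$, $\Delta(\h')$ and $\Delta(\h)\Delta(\h')$ is a square.

\begin{lem}\label{lem:generic}
All but $O(H^{11/2+\eps})$ pairs of primitive vectors of norm at most $H$ are generic.
\end{lem}

\begin{proof}
The form $f_{\h}$ is reducible exactly when the line $\h\cdot\x=0$ meets $C(\Q)$. The variety
\[
\{(\xi,\h,\h')\in C\times\mathbb A^6:\h\cdot\xi=0\}
\]
is a vector bundle over $C$, so it is irreducible, and it has degree $3$ over $\mathbb A^6$. The same holds with $\h'$ in place of $\h$. The three double covers $y^2=\Delta(\h)$, $y^2=\Delta(\h')$ and $y^2=\Delta(\h)\Delta(\h')$ are irreducible as well. We apply Lemma \ref{lem:thin} to these five covers.
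\end{proof}

\section{Large Sieve Inequalities}

\subsection{A mean value over line sections}

\begin{prop}\label{prop:lines}
Let $F$ be a nonsingular ternary cubic form, let $H,M\ge1$, and let $|\alpha_m|\le1$ be supported on squarefree integers. Then
\[
\sumstar_{|\h|\le H}\Bigl|\sum_{m\le M}\alpha_mm^2S_m(\h)\Bigr|\ll(HM)^{\eps}\mathcal B(H,M),
\]
where $\mathcal B(H,M)=H^{59/20}M+H^{18/5}M^{3/4}$.
\end{prop}

\begin{proof}
We first prove the bound with $b_{\h}(m)$ in place of $m^2S_m(\h)$. Put $P(\h)=\sum_{m\le M}\alpha_mb_{\h}(m)$ and $Y=M^5$. By complete multiplicativity,
\[
P(\h)^5=\sum_{m\le Y}\gamma_mb_{\h}(m).
\]
Here $\gamma_m\ll m^\eps$ does not depend on $\h$, and it is supported on the set $\mathcal N$ of sixth-power-free integers. Choose $\omega_{\h}$ of modulus $1$ with $|P(\h)|^5=\omega_{\h}P(\h)^5$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:duality}
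\Bigl(\ \sumstar_{|\h|\le H}|P(\h)|^5\Bigr)^2
\ll Y^{1+\eps}\sum_{m\in\mathcal N}e^{-m/Y}\Bigl|\ \sumstar_{|\h|\le H}\omega_{\h}b_{\h}(m)\Bigr|^2
\le Y^{1+\eps}\sumstar_{|\h|,|\h'|\le H}|G(\h,\h')|,
\end{equation}
where
\[
G(\h,\h')=\sum_{m\in\mathcal N}b_{\h}(m)b_{\h'}(m)e^{-m/Y}.
\]
Since $b_{\h}(m)\ll m^\eps$ on $\mathcal N$, we always have $G(\h,\h')\ll Y^{1+\eps}$.

Now let $(\h,\h')$ be generic, and define an Euler product $E(s)$ by
\[
\sum_{m\in\mathcal N}b_{\h}(m)b_{\h'}(m)m^{-s}=L(s,\sigma_{\h}\otimes\sigma_{\h'})E(s).
\]
Each factor of $E(s)$ is a polynomial in $p^{-s}$ of degree at most $9$ with bounded coefficients. By \eqref{eq:trace}, it has no linear term unless $p\mid\Delta(\h)\Delta(\h')$. Hence $E(s)$ is holomorphic and $O(H^\eps)$ for $\Re s\ge1/2+\eps$. We have
\[
G(\h,\h')=\frac1{2\pi i}\int_{(2)}L(s,\sigma_{\h}\otimes\sigma_{\h'})E(s)\Gamma(s)Y^s\,ds.
\]
We move the contour to $\Re s=1/2+\eps$. Both field discriminants are $O(H^6)$, so Lemma \ref{lem:artin} gives $G(\h,\h')\ll H^{6+\eps}Y^{1/2+\eps}$.

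By \eqref{eq:duality} and Lemma \ref{lem:generic}, we obtain
\[
\sumstar_{|\h|\le H}|P(\h)|^5\ll(HY)^\eps Y^{1/2}\bigl(H^{11/2}Y+H^{12}Y^{1/2}\bigr)^{1/2}
\ll(HY)^\eps\bigl(H^{11/4}Y+H^6Y^{3/4}\bigr).
\]
H\"older's inequality now gives
\[
\sumstar_{|\h|\le H}|P(\h)|\ll(HM)^\eps H^{12/5}\bigl(H^{11/20}M+H^{6/5}M^{3/4}\bigr)=(HM)^\eps\mathcal B(H,M).
\]

Finally, extend $c$ multiplicatively to squarefree integers. By \eqref{eq:mult} and \eqref{eq:Sp},
\[
\sum_{m\le M}\alpha_mm^2S_m(\h)=\sum_{r\le M}c(r)\sum_{m\le M/r}\alpha_{rm}b_{\h}(m),\qquad c(r)\ll r^{\eps-1/2}.
\]
We apply the bound just proved for each $r$. As $\mathcal B(H,M/r)\le r^{-3/4}\mathcal B(H,M)$, the sum over $r$ converges.
\end{proof}

\subsection{A mean square for arbitrary forms}

For the rest of this section, $F$ is absolutely irreducible of degree at least $2$ in $n\ge3$ variables. Let $L\ge1/2$ and let $q\le 2L$ be a positive integer. Let $|\alpha_d|\le1$ be supported on the squarefree multiples of $q$ in $(L,2L]$, and put
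\[
P(\h)=\sum_d\alpha_dS_d(\h).
\]

\begin{lem}\label{lem:edge}
We have $\sum_{|\h|\le2L}|P(\h)|^2\ll L^\eps/q$.
\end{lem}

\begin{proof}
Fix a non-negative Schwartz function $\Phi$ with $\Phi(\y)\ge1$ for $|\y|\le2$, and with $\hat\Phi$ supported in $|\y|\le1$. By Poisson summation,
\[
\sum_{\h}\Phi\Bigl(\frac{\h}{L}\Bigr)|P(\h)|^2
=L^n\sum_{d_1,d_2}\frac{\alpha_{d_1}\overline{\alpha_{d_2}}}{(d_1d_2)^n}
\sum_{\x_1,\x_2}\ \sum_{\mathbf m\in\Z^n}\hat\Phi\Bigl(L\Bigl(\mathbf m-\frac{\x_1}{d_1}+\frac{\x_2}{d_2}\Bigr)\Bigr),
\]
where $\x_i$ runs over representatives of the zeros of $F$ modulo $d_i$.

Write $r=(d_1,d_2)$ and $d_i=re_i$. Then $q\mid r$, and $r,e_1,e_2$ are pairwise coprime. Put
\[
\y=re_1e_2\mathbf m-e_2\x_1+e_1\x_2,
\]
so that the argument of $\hat\Phi$ is $L\y/(re_1e_2)$. A nonzero term has $|\y|\le4L/r$. By the homogeneity of $F$, it also has $e_1e_2\mid F(\y)$.

The vector $\y$ determines $\x_1$ modulo $e_1$ and $\x_2$ modulo $e_2$. There are at most $r^ng(r)$ choices for $\x_1$ modulo $r$, and each determines $\x_2$ modulo $r$ and then $\mathbf m$. By \eqref{eq:trivial}, the sum is therefore
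\[
\ll L^{\eps-n}\sum_{\substack{r\le2L\\ q\mid r}}r^{n-1}\sum_{|\y|\le4L/r}\#\{e_1,e_2\le2L/r:\ e_1e_2\mid F(\y)\}.
\]
By the divisor bound, the vectors with $F(\y)\ne0$ contribute $O((L/r)^{n+\eps})$ to the inner sum. By Lemma \ref{lem:zeros}, those with $F(\y)=0$ contribute $O((L/r)^{n-2+\eps}(L/r)^2)$, which is of the same size. We are left with $L^\eps\sum_r1/r\ll L^{2\eps}/q$.
\end{proof}

\subsection{Dilating the frequencies}

The bound of Lemma \ref{lem:edge} cannot be improved for $q=1$, since $P(\mathbf0)$ may have size $1$. However, the small nonzero frequencies carry only a small part of the total.

\begin{prop}\label{prop:dilate}
For $1\le H\le L$ we have
\[
\sum_{0<|\h|\le H}|P(\h)|^2\ll L^\eps\frac{H}{qL}.
\]
\end{prop}

\begin{proof}
Put $T=L/H$. If $T\le L^\eps$, or if $L$ is bounded, the claim follows from Lemma \ref{lem:edge}. Otherwise, let $\mathcal V$ be the set of primes in $(T,2T]$ that do not divide $q$. A positive integer up to $2L$ has $O(1/\eps)$ prime factors exceeding $T$, so $\#\mathcal V\gg T/\log T$.

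For $v\in\mathcal V$, we see from \eqref{eq:mult} that
\[
P(\h)=P(v\h)+\bigl(S_v(\h)-g(v)\bigr)P_v(\h),\qquad P_v(\h)=\sum_m\alpha_{vm}S_m(\h).
\]
The coefficients of $P_v$ are supported on the squarefree multiples of $q$ in $(L/v,2L/v]$, and $1\le H\le2L/v$. Thus Lemma \ref{lem:edge} applies to $P_v$. Together with \eqref{eq:trivial}, it gives
\[
\sum_{0<|\h|\le H}|P(\h)|^2\ll\sum_{0<|\h|\le H}|P(v\h)|^2+\frac{L^\eps}{qT^2}.
\]
We average this over $v\in\mathcal V$. The vectors $v\h$ are nonzero and have norm at most $2L$, and each one arises from $O(1/\eps)$ pairs $(v,\h)$. A second application of Lemma \ref{lem:edge} bounds the average by $O(L^\eps(\log T)/(qT))$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:level}}

We begin with (i). It suffices to bound $\sum_d\lambda_dR_d$, where $|\lambda_d|\le1$ is supported as in Lemma \ref{lem:poisson}. Let $H=B^{\eps-1}D$.

Write $\h=\ell\h_0$ with $\ell\ge1$ and $\h_0$ primitive, and write $d=qm$ with $q=(d,\ell)$. Since $d$ is squarefree we have $(m,\ell)=1$, so $S_d(\h)=g(q)S_m(\h_0)$ by \eqref{eq:mult}. For fixed $\ell$, $q$ and $t$, we apply Proposition \ref{prop:lines} with
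\[
\alpha_m=\lambda_{qm}m^{it}\Bigl(\frac{D}{qm}\Bigr)^2\quad\text{if }(m,\ell)=1,
\]
and $\alpha_m=0$ otherwise. This gives
\[
\sum_{0<|\h|\le H}\Bigl|\sum_d\lambda_dd^{it}S_d(\h)\Bigr|
\ll B^\eps\sum_{\ell\le H}\sum_{q\mid\ell}\frac1q\Bigl(\frac qD\Bigr)^2\mathcal B\Bigl(\frac H\ell,\frac{4D}q\Bigr)
\ll B^\eps D^{-2}\mathcal B(H,D).
\]
Since
\[
B^3D^{-2}\mathcal B(D/B,D)=B^{1/20}D^{39/20}+B^{-3/5}D^{47/20},
\]
part (i) follows from Lemma \ref{lem:poisson}.

For (ii), we may assume that $\alpha$ and $\beta$ are supported on squarefree numbers in $(L_1,2L_1]$ and $(L_2,2L_2]$ respectively, where $1/2\le L_1\le M$ and $1/2\le L_2\le N$. We may also assume that each is supported on one reduced class modulo $W$. Let $\lambda$ be the restriction of $\alpha*\beta$ to squarefree integers. We apply Lemma \ref{lem:poisson} with $D=L_1L_2$ and $\eps<\eta$, so that
\[
H=B^{\eps-1}L_1L_2\le\min(L_1,L_2).
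\]
If $H<1$, the sum over $\h$ is empty. Otherwise we detect the condition $(l,m)=1$ by M\"obius inversion. By \eqref{eq:mult},
\[
\sum_d\lambda_dd^{it}S_d(\h)=\sum_q\mu(q)\Bigl(\sum_{q\mid l}\alpha_ll^{it}S_l(\h)\Bigr)\Bigl(\sum_{q\mid m}\beta_mm^{it}S_m(\h)\Bigr).
\]
The Cauchy--Schwarz inequality in $\h$ and Proposition \ref{prop:dilate} now give
\[
\sum_d\lambda_dR_d\ll1+B^{n+\eps}\sum_{q\le2L_1}\frac{H}{q\sqrt{L_1L_2}}\ll B^{n-1+3\eps}\sqrt{L_1L_2}.
\]
This proves (ii). \qed

\section{Proof of Theorem \ref{thm:squares}}

Write $Q(u,v)=au^2+buv+cv^2$, $\delta=b^2-4ac$ and $k=\Q(\sqrt\delta)$. Since $\delta$ is not a square, we have $a\ne0$. Choose $\x_0\in\Z^3$ with $F(\x_0)\ne0$, and put $\ba=F(\x_0)\x_0$. Then $F(\ba)=F(\x_0)^4$ is a nonzero square.

Let $\Sigma$ be a finite set of primes containing the divisors of $2\delta$ and the primes of bad reduction for $F$, and large enough that $g(p)<1$ for $p\notin\Sigma$. Let $\mathcal P$ be the set of primes outside $\Sigma$ that are inert in $k$. By \eqref{eq:gp} and Mertens' theorem for arithmetic progressions, sifting by $\mathcal P$ is a problem of dimension $1/2$, with $V(z)\asymp(\log z)^{-1/2}$.

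\subsection{Norms}

Let $W$ be a power of $\prod_{p\in\Sigma}p$, so large that $F(\x)$ is a nonzero square in $\Q_p$ whenever $p\in\Sigma$ and $\x\equiv\ba \bmod W$. Choose a nonzero smooth function $0\le w\le1$ supported in $\{|\y|\le1,\ 0<F(\y)<1\}$.

We apply Lemma \ref{lem:half} to the values $F(\x)$ with $\x\equiv\ba \bmod W$, weighted by $w(\x/B)$. We take $z=B^{3/2}$ and $z^s=B^{1.51}$, so that $s>1$. By Theorem \ref{thm:level}(i),
\[
\sum_{d\le B^{1.51}}|R_d|\ll B^{2.995}.
\]
Hence there are $\gg B^3/\sqrt{\log B}$ points $\x\equiv\ba \bmod W$ with $|\x|\le B$ and $0<F(\x)<B^3$, such that no prime of $\mathcal P$ below $B^{3/2}$ divides $F(\x)$.

For such a point, at most one prime of $\mathcal P$ divides $F(\x)$. The Hilbert symbol $(F(\x),\delta)_v$ equals $1$ at the real place, at the primes of $\Sigma$, at the primes that split in $k$, and at the primes of $\mathcal P$ not dividing $F(\x)$. This accounts for all places with at most one exception, and the product formula rules out that exception. By the Hasse norm theorem, $F(\x)$ is the norm of an element of $k$.

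\subsection{Integral representations}

We claim that there is an integer $m\ge1$, depending only on $\delta$, with the following property: if a positive integer $\nu$ is the norm of some $\xi\in k$, then $m^2\nu=U^2-\delta V^2$ for some $U,V\in\Z$.

Every inert prime divides $\nu$ to an even power, so there is an integral ideal $\mathfrak n$ of norm $\nu$. The fractional ideal $\xi\mathfrak n^{-1}$ has norm $1$, and so equals $\mathfrak b/\bar{\mathfrak b}$ for some ideal $\mathfrak b$. After multiplying $\xi$ by a number of the form $\bar\beta/\beta$, we may assume that $\mathfrak b$ belongs to a fixed finite set of integral representatives of the class group. Then $\xi\,\mathrm N\mathfrak b$ generates $\mathfrak n\mathfrak b^2$, so it is an algebraic integer. Hence $m\xi\in\Z[\sqrt\delta]$ for a fixed $m$, which proves the claim.

We apply this with $\nu=F(\x)$. Since $Q(U-bV,2aV)=a(U^2-\delta V^2)$, the form $Q$ represents $am^2F(\x)$. It therefore represents
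\[
(am^2)^2\cdot am^2F(\x)=F(am^2\x).
\]
Replacing $B$ by $B/(|a|m^2)$ gives the lower bound in the theorem.

\subsection{The upper bound}

We recall Serre's argument for completeness. For $p\in\mathcal P$ the form $Q$ is anisotropic modulo $p$, so $p$ cannot divide a value of $Q$ exactly once. By Hensel's lemma, the classes $\x \bmod p^2$ with $p\,\|\,F(\x)$ have density
\[
g_1(p)=(g(p)-p^{-3})(1-p^{-1})=p^{-1}+O(p^{-3/2}).
\]
Take $z=B^{1/20}$. If $d\mid\Pi(z)$ and $d\le z^2$, then the number of $|\x|\le B$ with $p\,\|\,F(\x)$ for all $p\mid d$ is $8B^3g_1(d)+O(d^2B^2)$. We attach to each $\x$ the product of the primes $p\mid\Pi(z)$ with $p\,\|\,F(\x)$, and apply the upper bound in Lemma \ref{lem:half} with $s=2$. This gives $O(B^3/\sqrt{\log B})$ points. \qed

\section{Proof of Theorem \ref{thm:P2}}

Take $W=1$ and $w$ as in the previous section, and let $\mathcal P$ be the set of all primes. By hypothesis $g(p)<1$ for every $p$. By \eqref{eq:gp}, the sieve has dimension $1$, and $V(z)\log z$ tends to a positive limit. Fix a small $\eta>0$. In this section, the constants in terms $O(\eta)$ do not depend on $\eta$. We put
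\[
U=B^{1-\eta},\qquad z=U^{1/2},\qquad y=B^{4/3},\qquad
Y=2e^\gamma XV(z)\frac{\log z}{\log B}\asymp\frac{B^3}{\log B},
\]
and write $u_p=\log p/\log B$. Let $\mathcal S$ be the sum of $w(\x/B)$ over the points with $(F(\x),\Pi(z))=1$, and let $\mathcal S_p$ be the part of this sum with $p\mid F(\x)$.

\subsection{Sieve bounds}

We apply Lemma \ref{lem:linear} with $D=U^2$, so that $s=4$. By Theorem \ref{thm:level}(ii) with $M=N=U$, the remainder is $O(B^{3-\eta+\eps})$. Thus
\begin{equation}\label{eq:lower}
\mathcal S\ge\bigl(\tfrac12\log3+O(\eta)\bigr)Y.
\end{equation}
We next show that, for any weights $0\le\theta_p\le1$,
\begin{equation}\label{eq:upper}
\sum_{z\le p<y}\theta_p\mathcal S_p\le Y\Bigl(\sum_{z\le p<U}\frac{\theta_pg(p)}{2-u_p}+\sum_{U\le p<y}\frac{\theta_pg(p)}{3/2-u_p}+O(\eta)\Bigr).
\end{equation}
The values divisible by $p\ge z$ form a sieve problem with $g(p)X$ in place of $X$, and with remainders $R_{pd}$.

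We split the primes $z\le p<U$ into ranges $P/2\le p<P$, where $P=2^{-j}U>z$. In each range we use Lemma \ref{lem:linear} with $D=U^2/P$, so that $2\le s\le3$. The main terms give the first sum in \eqref{eq:upper}. We factor each sieve weight into sequences supported on $[1,U/P]$ and $[1,U]$, and attach $p$ to the first of them. The remainder is then a bilinear form with bounded coefficients and $M=N=U$. By Theorem \ref{thm:level}(ii) it is $O(B^{3-\eta+\eps})$.

For $U\le p<y$ we take $D=B^{3/2}/p$, and sift only by the primes below $D^{1/2}$, which is less than $z$. Lemma \ref{lem:linear} with $s=2$ gives the second sum in \eqref{eq:upper}. By Theorem \ref{thm:level}(i), the remainders contribute
\[
\ll\sum_{d\le B^{3/2}}|R_d|\ll B^{3-1/40+\eps}.
\]
This proves \eqref{eq:upper}.

\subsection{The weighted sum}

We use Richert's weights \cite{Ric},
\[
\Theta(\x)=1-\frac43\sum_{\substack{p\mid F(\x)\\ p<y}}\Bigl(1-\frac{3u_p}4\Bigr).
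\]
Clearly $\Theta(\x)\le1$. Suppose that $0<F(\x)<B^3$ and that $F(\x)$ has at least three distinct prime factors. Including the primes $p\ge y$ can only decrease the sum over $p$, so that sum is at least $3-9/4$. Hence $\Theta(\x)\le0$.

By \eqref{eq:lower}, \eqref{eq:upper} and Mertens' theorem,
\[
\sum_{(F(\x),\Pi(z))=1}w(\x/B)\Theta(\x)\ge(c_0+O(\eta))Y,
\]
where
\begin{align*}
c_0&=\frac12\log3-\frac43\Bigl(\int_{1/2}^1\frac{1-3u/4}{u(2-u)}\,du+\int_1^{4/3}\frac{1-3u/4}{u(3/2-u)}\,du\Bigr)\\
&=\frac{11}6\log3-\frac{25}9\log2>0.088.
\end{align*}
The sifted points at which $F(\x)$ has at most two distinct prime factors therefore have total weight at least $(c_0+O(\eta))Y$.

\subsection{Square factors}

It remains to discard the sifted points with $p^2\mid F(\x)$ for some $p\ge z$. We consider three ranges.

First let $z\le p<U$. There are $O((B/p)^3)$ points divisible by $p$. At any other zero of $F$ modulo $p$, some partial derivative is nonzero modulo $p$. Once the other two coordinates are fixed, the corresponding coordinate lies in at most three classes modulo $p^2$. This range therefore contributes
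\[
\ll\sum_{z\le p<U}B^2(1+B/p^2)\ll B^{3-\eta}+B^3/z.
\]

The range $U\le p\le B^{1+\eta}$ contributes at most $\sum_p\mathcal S_p$, which is $O(\eta)Y$ by \eqref{eq:upper}.

Finally, if $p>B^{1+\eta}$, then $F(\x)$ lies in a set of $O(B^{2-\eta})$ integers. The form $F(\x)-F(\x')$ in six variables is nonsingular, so by Lemma \ref{lem:zeros} it has $O(B^{4+\eps})$ zeros of norm at most $B$. By the Cauchy--Schwarz inequality, this range contributes $O(B^{3-\eta/2+\eps})$.

For sufficiently small $\eta$ and large $B$, the points that remain have total weight at least $c_0Y/2$. As $w\le1$, the theorem follows. \qed

\end{document}
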